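\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\CC}{\mathcal{C}}

\title[Almost non-negative curvature and $\pi_1$]{Fundamental groups of almost non-negatively curved manifolds: dimension six and torus actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the Fukaya--Yamaguchi conjecture and the torsion in the center conjecture of Kapovitch, Petrunin and Tuschmann in dimensions at most six, without any symmetry assumption. In all dimensions, we remove the local smoothness hypothesis from Wiemeler's theorem on manifolds with a torus action, and we extend it to strata of dimension two.
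\end{abstract}

\maketitle

\section{Introduction}

A closed connected smooth manifold is \emph{almost non-negatively curved} if, for every $\varepsilon>0$, it has a metric with $\sec\geq-\varepsilon$ and $\diam\leq1$. Its fundamental group is virtually nilpotent by work of Fukaya and Yamaguchi \cite{FY}. Kapovitch, Petrunin and Tuschmann \cite{KPT} bounded the index of the nilpotent subgroup by a constant $C(m)$ depending only on the dimension $m$. Two conjectures describe this subgroup more closely. We call a group \emph{$C$-abelian} if it has an abelian subgroup of index at most $C$.

\begin{conj}[\cite{FY}]\label{conj:FY}
If $M^m$ is complete with $\sec\geq0$, then $\pi_1(M)$ is $C(m)$-abelian.
\end{conj}

\begin{conj}[\cite{KPT}]\label{conj:KPT}
If $M^m$ is almost non-negatively curved, then $\pi_1(M)$ has a nilpotent subgroup of index at most $C(m)$ whose torsion is central.
\end{conj}

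Bru\`e, Naber and Semola proved Conjecture~\ref{conj:FY} for $m\leq4$ \cite{BNS1} and disproved its analogue for closed manifolds of positive Ricci curvature \cite{BNS2}. A version of Conjecture~\ref{conj:KPT} for towers of fiber bundles is proved in \cite{KPT2}. Recently Wiemeler \cite[Theorem 1.2]{Wi} showed that $\pi_1(M)$ is $C(m)$-abelian if $M$ is almost non-negatively curved and carries a continuous torus action whose orbit space has a stratum of dimension at most one. In the absence of a zero-dimensional stratum he requires the action to be locally smooth.

Our main result is that, up to dimension six, both conjectures hold without any symmetry.

\begin{theorem}\label{thm:six}
There is a constant $C$ such that the fundamental group of every almost non-negatively curved manifold $M$ of dimension $m\leq6$ has a nilpotent subgroup $\Gamma$ of index at most $C$ whose torsion is central. If $\pi_1(M)$ is finite, $\Gamma$ can be chosen cyclic for $m\leq5$, and abelian with two generators for $m=6$.
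\end{theorem}

\begin{cor}\label{cor:FY}
Conjecture~\ref{conj:FY} holds for $m\leq6$, and for non-compact manifolds of dimension seven.
\end{cor}

In particular, the fundamental group of a closed positively curved five-manifold has a cyclic subgroup of universally bounded index. This is the five-dimensional case of Rong's conjecture that the pinching assumption in \cite{Ro} is unnecessary.

In arbitrary dimension we strengthen Wiemeler's theorem. If a torus $T$ acts on $M$, a (closed) \emph{stratum} of $M/T$ is a set $N/T$, where $N$ is a component of the fixed point set of a possibly trivial subtorus.

\begin{theorem}\label{thm:torus}
Let a torus $T$ act continuously on an almost non-negatively curved manifold $M^m$, and let $M/T$ have a stratum of dimension $d$.
\begin{enumerate}
\item[(a)] If $d\leq1$, then $\pi_1(M)$ is $C(m)$-abelian.
\item[(b)] If $d=2$, then $\pi_1(M)$ has a subgroup of index at most $C(m)$ whose commutator subgroup is cyclic and central.
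\end{enumerate}
\end{theorem}

The conclusion of (a) fails for $d=2$, so the range in (a) is optimal. For isometric actions we raise the bound three in \cite[Theorem 3.6(a)]{Wi} to five.

\begin{cor}\label{cor:isom}
Let a torus $T$ act isometrically on a closed manifold $M^m$ with $\sec\geq0$. Suppose that a subtorus has a fixed point component of dimension at most six, or that $M/T$ has a stratum of dimension at most five with constant isotropy group. Then $\pi_1(M)$ is $C(m)$-abelian.
\end{cor}

We do not settle either conjecture for closed manifolds of dimension seven or more. Section~\ref{sec:examples} indicates where the argument stops.

The proof of Theorem~\ref{thm:six} rests on an integer $\epsilon_E(X)$ attached to a free action of $E=(\Z/q)^r$, where $q$ is large compared with the Betti numbers of $X$. It takes the place of the Euler characteristic of $X/T^r$, although no torus need act. If $X$ is a simply connected closed six-manifold and $r=2$, Poincar\'e duality makes it positive. On the other hand we show, in every dimension, that it vanishes if $X$ is almost non-negatively curved and $E$ lies in a sufficiently non-abelian group acting freely and isometrically (Theorem~\ref{thm:vanish}).

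Several tools are borrowed. The study of free actions through commutative algebra goes back to Carlsson \cite{Ca}; see \cite{Mu} for actions of large abelian groups. Lifted convex coverings were used by Fujioka \cite{Fu} to compute Euler characteristics of collapsed spaces. The iterated rescaling follows Gromov \cite{Gr2} and Yamaguchi \cite{Ya}. Lemma~\ref{lem:orbit} adapts the homotopy lifting argument of Perelman \cite{Pe2} and the norm argument of \cite[Section 3]{KPT}. Theorem~\ref{thm:torus} builds on Wiemeler's fixed point lemma.

Section~\ref{sec:lemmas} contains the algebra. Theorem~\ref{thm:six} and Corollary~\ref{cor:FY} are proved in Section~\ref{sec:curv}, and the results on torus actions in Section~\ref{sec:torus}. Section~\ref{sec:examples} gives examples.

\section{The main technical lemmas}\label{sec:lemmas}

In this section and the next, all objects depend on a suppressed index $i\in\mathbb N$, unless they are called \emph{fixed}. We choose a non-principal ultrafilter on $\mathbb N$. Limits are taken along it, and assertions are meant to hold for a set of indices belonging to it. A positive number is \emph{large} if it tends to infinity, and \emph{bounded} otherwise. Thus a bounded integer may be regarded as fixed. The dimension $m$ is fixed, and $p$ is a prime, either fixed or large. We write $\kk$ for the ultraproduct of the fields $\F_p$, $\nu$ for the $p$-adic valuation with $\nu(p)=1$, and $\varphi$ for Euler's function.

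\subsection{A secondary Euler characteristic}

Let $H$ be a finite $p$-group. A complex $\CC$ of free $\Z_pH$-modules in degrees $0,\dots,m$ is \emph{tame} if $H_*(\CC)$ is finitely generated and $\dim H_*(\CC/p)$ is bounded. Since $\Z_pH$ is local and Noetherian, $\CC$ is then homotopy equivalent to a \emph{minimal model} $F$. This is a finitely generated free complex whose differential $\partial$ vanishes modulo the maximal ideal. A homotopy equivalence between minimal complexes is an isomorphism.

Suppose that $H$ is abelian of bounded rank. Then $F_n$ has bounded rank. Indeed, this rank is $\dim H_n(\CC\otimes_H\F_p)$, which is controlled by the spectral sequence with terms $H_a(H;H_b(\CC/p))$. Moreover, there is a fixed $J\geq 1$ such that
\begin{equation}\label{eq:ghost}
(g-1)^J\text{ is null-homotopic on }F/p\quad\text{for all }g\in H.
\end{equation}
This holds because a bounded power of $g-1$ is zero on $H_*(F/p)$, and a composite of $m+1$ chain maps of $F/p$ which are zero on homology is null-homotopic.

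Call $H$ \emph{big of rank $r$} if it is a product of a fixed number $r\geq1$ of cyclic $p$-groups $\langle g_j\rangle$ of large orders $q_j$. With $u_j=g_j-1$ we have $\F_pH=\F_p[u_1,\dots,u_r]/(u_j^{q_j})$. Taking the class in $\kk$ of each coefficient assigns to an element of $\F_pH$ a \emph{limit} in $\Lambda=\kk[[u_1,\dots,u_r]]$. This respects sums and products. So $F/p$ has a limit $\hat F$, a finite free complex over $\Lambda$. By \eqref{eq:ghost} its homology has finite length, and we put
\[\epsilon_H(\CC)=\sum_n(-1)^n\dim_\kk H_n(\hat F).\]
A change of generators only changes coordinates in $\Lambda$. Homotopy equivalences and mapping cones of complexes of bounded rank pass to the limit. Hence $\epsilon_H$ may be computed from any model of bounded rank, and it is additive in short exact sequences of tame complexes.

If $H$ acts freely and smoothly on an $m$-manifold $U$, let $\CC(U)$ be the chain complex over $\Z_p$ of an invariant triangulation. When it is tame we call $U$ tame and write $\epsilon_H(U)=\epsilon_H(\CC(U))$.

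\begin{lemma}\label{lem:duality}
Let a big group $H$ of rank $r$ act freely on a tame manifold $U$ which is homotopy equivalent to a simply connected closed $n$-manifold. Then $n-r=2$ or $n-r\geq4$. If $n-r\in\{2,4\}$, then $\epsilon_H(U)>0$.
\end{lemma}
\begin{proof}
Let $R=\F_pH$, let $F$ be the minimal model reduced modulo $p$, and put $b_j=\dim_\kk H_j(\hat F)$. The socle of the highest non-zero $F_j$ consists of cycles. So this module is $F_n$, it has rank one, and the transfer $H_n(U/H;\F_p)\to H_n(U;\F_p)$ is onto. Cap product with a preimage of the fundamental class is therefore a homotopy equivalence $\Hom_R(F_{n-*},R)\to F_*$, semilinear for $g\mapsto g^{-1}$. It passes to the limit. For a $\Lambda$-module $L$ of finite length, $\mathrm{Ext}^j_\Lambda(L,\Lambda)$ vanishes for $j\neq r$ and has the length of $L$ for $j=r$. It follows that
\[b_j=b_{n-r-j}\quad\text{for all }j.\]

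As $U$ is simply connected, $F_2\to F_1\to F_0\to\F_p\to0$ is exact. In suitable bases $F_1\to F_0$ is the map $(u_1,\dots,u_r)\colon R^r\to R$. The Koszul relations lie in the image of $F_2$, hence also in that of $\hat F_2$. So $b_0=1$ and $b_1=0$. If $b_2$ were zero, $\hat F_2$ would be a term of the minimal resolution of $\kk$ over $\Lambda$, of rank $\binom r2$. But its rank is
\[\dim H_2(U/H;\F_p)\geq\dim H_2(H;\F_p)=\tbinom r2+r.\]
Thus $b_2\neq0$, and both claims follow from the symmetry of the $b_j$.
\end{proof}

\subsection{Reidemeister torsion}

Let $H$ be an abelian $p$-group of bounded rank and large order. Then $H=H_0\times H_1$ with $|H_0|$ bounded and $H_1$ big. We call the rank of $H_1$ the \emph{essential rank} of $H$. For a tame complex $\CC$ and a character $\xi\colon H\to\overline{\Q}_p^\times$ of large order, put $\mathcal O=\Z_p[\xi(H)]$ and
\[\ell_\xi(\CC)=\sum_n(-1)^n\,\mathrm{length}_{\mathcal O}\,H_n(\CC\otimes_\xi\mathcal O).\]

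\begin{lemma}\label{lem:char}
\begin{enumerate}
\item[(a)] The number $\ell_\xi(\CC)$ is finite, bounded in absolute value, and independent of $\xi$. Denote it by $\ell_H(\CC)$. It equals $\epsilon_H(\CC)$ if $H$ is cyclic, and it vanishes if $H$ has essential rank at least two.
\item[(b)] If $H'\subset H$ has large order, then $\ell_{H'}(\CC)=0$ if and only if $\ell_H(\CC)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $\zeta=\xi(g)$ generate $\xi(H)$, let $q$ be its order, and put $\pi=\zeta-1$. Then $\mathcal O/p=\F_p[\pi]/(\pi^{\varphi(q)})$. Lift the homotopy in \eqref{eq:ghost} to a map $h$ on $F$, so that
\begin{equation}\label{eq:Delta}
\Delta:=\partial h+h\partial\equiv(g-1)^J\pmod p.
\end{equation}
Since $\varphi(q)>J$, the map $\Delta$ is $\pi^J$ times an automorphism of $F\otimes_\xi\mathcal O$. Hence this complex is a direct sum of boundedly many two-term complexes $\pi^a\colon\mathcal O\to\mathcal O$ with $a\leq J$. Its reduction modulo $p$ has a limit $\hat F_\xi$ over $\kk[[\pi]]$, which decomposes in the same way. So
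\begin{equation}\label{eq:ell}
\ell_\xi(\CC)=\sum_n(-1)^n\dim_\kk H_n(\hat F_\xi).
\end{equation}
The elements of $\xi(H_0)$ are powers of $\zeta$ with exponent divisible by a large power of $p$, so their limit is $1$. Thus $\hat F_\xi=\hat L\otimes_\Lambda\kk[[\pi]]$, where $\hat L$ is the limit of the $\F_pH_1$-complex $F\otimes_{H_0}\F_p$ and $\Lambda\to\kk[[\pi]]$ is onto. By \eqref{eq:ghost}, $H_*(\hat L)$ has finite length. If the essential rank $r$ is one, then $\Lambda\cong\kk[[\pi]]$, and \eqref{eq:ell} is the Euler characteristic of $H_*(\hat L)$. If $r\geq2$, the kernel is generated by a regular sequence of length $r-1$. Then $\hat F_\xi$ is an iterated mapping cone of endomorphisms, starting from $\hat L$, and \eqref{eq:ell} is zero.

(b) Choose bases of $F$ and let $\tau(\xi)$ be the Reidemeister torsion of the acyclic complex $F\otimes_\xi\overline{\Q}_p$. The decomposition above gives $\ell_\xi=\varphi(q)\,\nu(\tau(\xi))$. For a character $\xi'$ of $H'$ of large order, $F\otimes_{\xi'}\overline{\Q}_p$ is the direct sum of these complexes over all extensions $\xi$ of $\xi'$. Use coset representatives to obtain bases over $H'$. Then $\tau(\xi')=\pm\prod\tau(\xi)$, since the base changes cancel in a complex of Euler characteristic zero. So $\ell_{H'}$ is a positive multiple of $\ell_H$.
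\end{proof}

A self-map of a lens space of dimension $2l-1$ which acts on $\pi_1=\Z/q$ by $t$ has degree $t^l$ modulo $q$. The next lemma is a version of this fact for tame complexes.

\begin{lemma}\label{lem:trace}
Let $A$ be a cyclic $p$-group and $\sigma$ an automorphism of $A$ whose order is a large power of $p$. Let $\CC$ be a tame complex over $A$ with a $\sigma$-semilinear homotopy equivalence $\phi\colon\CC\to\CC$. If the eigenvalues of $\phi$ on $H_*(\CC)\otimes\Q_p$ are roots of unity, then $\ell_A(\CC)=0$.
\end{lemma}
\begin{proof}
Write $\ell=\ell_A(\CC)$, $\Z_pA=\Z_p[x]/(x^q-1)$ and $\sigma(x)=x^t$, with a positive integer $t\equiv1\bmod p$. Take $g=x$ in \eqref{eq:Delta}, and let $P,Q\in\Z_p[x]$ represent
\[\det(\partial\Delta+h\colon F_{\rm odd}\to F_{\rm even})\quad\text{and}\quad\det(\Delta|F_{\rm odd}).\]
Let $\zeta$ be a $q$-th root of unity whose order $n$ satisfies $\varphi(n)>J$. At $x=\zeta$ the map $h\Delta^{-1}$ is a chain contraction, so the torsion is $\tau(\zeta)=P(\zeta)/Q(\zeta)$. Let $d_P,d_Q$ be the orders of vanishing at $x=1$ of $P,Q$ modulo $p$. By \eqref{eq:Delta}, $d_Q$ is bounded. Taking valuations at a primitive $\zeta$ gives $d_P-d_Q=\ell$. Choose a fixed $D\geq\max(1,d_P,d_Q)$. By the Newton polygon, each zero $x$ of $PQ$ with $\nu(x-1)>0$ has $\nu(x-1)\geq1/D$.

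On the minimal model, $\phi$ is a semilinear isomorphism. Therefore
\begin{equation}\label{eq:galois}
\tau(\zeta^t)=\omega(\zeta)\,\tau(\zeta)
\end{equation}
for the above $\zeta$. Here $\omega\in\Z_p[x]$ represents the alternating product of the determinants of the matrices of $\phi$, which is a unit of $\Z_pA$.

We now choose a power $q_0$ of $p$ and a number $\rho$. If $p$ is large, let $q_0=1$ and $\rho=1/(4D)$. If $p$ is fixed, let $\rho=2$ and let $q_0$ be a sufficiently high fixed power. In both cases
\[\varphi(pq_0)>J,\qquad\rho>\tfrac1{p-1},\qquad\nu(x-1)\geq\tfrac1D\ \Rightarrow\ \nu(x^{q_0}-1)>\rho.\]
Put $P_*(y)=\prod_{x^{q_0}=y}P(x)$, and define $Q_*,\omega_*$ in the same way. These polynomials over $\Z_p$ are congruent to $P,Q,\omega$ modulo $p$. Up to sign and inversion, $\omega_*(1)$ is the alternating product of the determinants of $\phi$ on the $\langle x^{q_0}\rangle$-coinvariants of $H_*(\CC)\otimes\Q_p$. So $\omega_*(1)$ is a root of unity. Let $q_1=q/q_0$. By \eqref{eq:galois}, the polynomial
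\[\Psi(y)=P_*(y^t)Q_*(y)-\omega_*(y)P_*(y)Q_*(y^t)\]
is divisible by $(y^{q_1}-1)/(y-1)$ in $\Z_p[y]$.

Substitute $y=e^z$. We work in the ring of Laurent series $\sum c_jz^j$ over $\mathbb C_p$ converging on the circle $\nu(z)=\rho$, with the valuation $\min_j(\nu(c_j)+j\rho)$. There $\nu(\Psi(e^z))\geq\nu(q_1)$. By Weierstrass preparation, $P_*$ is a unit of $\Z_p[[y-1]]$ times $d_P$ factors $y-y_j$ with $\nu(y_j-1)>\rho$. Each such factor has the form $z(1+w_j)$ with $\nu(w_j)>0$. The same applies to $Q_*$. Hence $P_*(e^z)/Q_*(e^z)$ is a constant times $z^\ell(1+w(z))$, with $\nu(w)>0$. Dividing $\Psi$ by $P_*(y)Q_*(y^t)$, whose valuation is at most $2D\rho$, gives
\[t^\ell\,\frac{1+w(tz)}{1+w(z)}=\omega_*(e^z)\,(1+w'(z)),\qquad\nu(w')\geq\nu(q_1)-2D\rho>\tfrac1{p-1}.\]
Take logarithms and compare constant terms. The fraction contributes zero, and $\omega_*$ contributes $\log\omega_*(1)=0$. So
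\[\nu(\ell\log t)\geq\nu(q_1)-2D\rho.\]

Suppose that $\ell\neq0$. For large $p$ this says $\nu(\log t)\geq\nu(q)-\frac12$, so $t\equiv1\bmod q$. For fixed $p$ it says that $\nu(q)-\nu(\log t)$ is bounded above, so $t$ has bounded order modulo $q$. Both contradict the assumption on $\sigma$.
\end{proof}

\subsection{Non-abelian groups}

A \emph{Heisenberg pair} $(G,E)$ consists of a finite $p$-group $G=\langle a,b\rangle$ in which $c=[a,b]$ is central, and a subgroup $E=Z\times Z'$ such that
\begin{itemize}
\item $Z$ and $Z'$ are cyclic of the same large order $q$;
\item $Z\subset\langle c^j\rangle$ for every fixed $j\geq1$;
\item $E$ lies in every subgroup of $G$ of bounded index.
\end{itemize}

\begin{lemma}\label{lem:pair}
Let $P$ be a finite $p$-group whose abelian subgroups have bounded rank. Then $P$ has an abelian subgroup of bounded index or contains a Heisenberg pair.
\end{lemma}
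\begin{proof}
Assume that all abelian subgroups have large index. If $p$ is large, take a non-central $a$ in the second center of $P$, and $b$ not commuting with $a$. Let $Z\subset\langle c\rangle$ have order $p$. Since $G$ is not cyclic and $p$ is odd, $G$ has another subgroup $Z'$ of order $p$. No proper subgroup of $G$ has bounded index, so we are done.

Let $p$ be fixed. Choose a maximal abelian normal subgroup $B\subset P$, and put $S=\mathrm{End}(B)$. The group $P/B$ has large order and embeds in $S^\times$, while $S$ has bounded additive rank. So $P/B$ contains an element $1+n$, where $n\in p^2S$ has large additive order $p^e$. For $j=\lceil e/2\rceil$ the binomial formula gives $(1+n)^{p^j}=1+n'$, where $n'$ is $p^jn$ times a unit commuting with $n$. Thus $n'^2=0$ and $n'$ has large order. Let $b\in P$ induce $1+n'$, and choose $a\in B$ with $n'(a)$ of large order. Then $c$ is central in $G=\langle a,b\rangle$ and has large order $p^f$.

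The quotient of $G$ by its center is $(\Z/p^f)^2$. So the $p^{\lceil f/2\rceil}$-th powers of $a$ and $b$ generate an abelian group with two cyclic factors of large order. One of these factors, say $B'$, meets $\langle c\rangle$ trivially. Choose a large power $q$ of $p$ such that $|B'|/q$ and $p^f/q$ are large. Let $Z\subset\langle c\rangle$ and $Z'\subset B'$ have order $q$. For every fixed $j$, each element of $E$ is a $j$-th power in $G$, which gives the last property.
\end{proof}

\begin{lemma}\label{lem:main}
Let $(G,E)$ be a Heisenberg pair, and let a subgroup $G'\subset G$ of bounded index act freely on an $m$-manifold $U$. Let $\beta\colon G'\to\R/\Z$ be a homomorphism, and $\theta\colon U\to\R/\Z$ a continuous $\beta$-equivariant map. Let $\bar U\to U$ be the pullback of $\R\to\R/\Z$, with generating deck transformation $\eta$. If $\bar U$ is tame and the eigenvalues of $\eta$ on $H_*(\bar U;\Q)$ are roots of unity, then $\epsilon_E(U)=0$.
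\end{lemma}
\begin{proof}
By the Wang sequence $U$ is tame. The group $\Gamma=\{(g,v)\in G'\times\R:\beta(g)=v\bmod\Z\}$ acts freely on $\bar U$. It contains $K=\ker\beta$ and the central element $\eta=(1,1)$. Let $L$ be the Fitting summand of $H_*(\bar U;\Z_p)$ on which $\eta-1$ is topologically nilpotent. The Fitting decomposition of the minimal model of $\CC(\bar U)$ over $K$ gives a tame direct summand $\CC'$ with homology $L$. Every $\gamma\in\Gamma$ preserves $L$, and so induces a semilinear homotopy equivalence of $\CC'$. Its eigenvalues on $L\otimes\Q_p$ are roots of unity, because a power of $\gamma$ lies in $\langle\eta\rangle$.

\emph{Step 1: $Z\subset K$ and $\ell_Z(\CC')=0$.} Choose a fixed $j$ with $a^j,b^j\in G'$. Since $\beta(G')$ is a cyclic $p$-group, we may assume by symmetry that $\beta(a^j)$ is a multiple of $\beta(b^j)$. Then $x=a^jy^{-l}\in K$ for $y=b^j$ and some $l$. The abelian group $B=\langle x,c^{j^2}\rangle\subset K$ contains $Z$ and is normalized by $y$.

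If $B$ has essential rank two, Lemma~\ref{lem:char} gives the claim. Otherwise the $j'$-th powers in $B$ form a cyclic group $A$ for some fixed $j'$. Since $[x^{j'},y]=c^{j^2j'}$ is central of large order, $y$ acts on $A$ with large order. Lemma~\ref{lem:trace}, applied to a lift of $y$ to $\Gamma$, gives $\ell_A(\CC')=0$. By Lemma~\ref{lem:char}(b), $\ell_B(\CC')$ and $\ell_Z(\CC')$ vanish as well.

\emph{Step 2.} Choose a generator $g$ of $Z'$ with $\beta(g)=1/s$, where $s$ divides $q$. Put $K_E=K\cap E=Z\times\langle g^s\rangle$ and $\gamma=(g,1/s)$. The preimage of $E$ in $\Gamma$ is $K_E\times\langle\gamma\rangle$. So $\CC(U)$ is homotopy equivalent to the mapping cone of
\[\gamma\otimes1-1\otimes g\quad\text{on}\quad F\otimes_{K_E}\Z_pE,\]
where $F$ is the minimal model of $\CC(\bar U)$ over $K_E$. If $s$ is bounded, the complex $F\otimes_{K_E}\Z_pE$ is tame, and $\epsilon_E(U)=0$ by additivity.

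Let $s$ be large. Write $\Lambda=\kk[[u,w]]$, where $u$ belongs to $Z$ and $w=g-1$. Let $\xi$ be a character of $K_E$ which is faithful on $Z$ and trivial on $g^s$, and identify $\pi$ with $u$. The limit of $g^s=1+w^s$ is $1$. Hence the limit of $F\otimes_{K_E}\F_pE$ has homology $H_*(\hat F_\xi)\otimes_\kk\kk[[w]]$. On this module $\gamma-1-w$ is injective, and in each degree its cokernel has the dimension of the generalized kernel of $\gamma-1$ on $H_*(\hat F_\xi)$.

This generalized kernel is $H_*(\hat F'_\xi)$, where $F'$ is the Fitting summand of $F$ on which $\gamma-1$ is topologically nilpotent. By \eqref{eq:ell}, $\epsilon_E(U)=\ell_{K_E}(F')$. Since $\gamma^q=\eta^{q/s}$ and $q$ is a power of $p$, the homology of $F'$ is $L$. So $F'\simeq\CC'$ over $K_E$. Step 1 and Lemma~\ref{lem:char}(b) finish the proof.
\end{proof}

\section{Almost non-negative sectional curvature}\label{sec:curv}

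The geometric part of the argument is the following theorem, which holds in all dimensions.

\begin{theorem}\label{thm:vanish}
Let $X$ be a closed connected $m$-manifold with $\sec\geq-o(1)$ and $\diam\leq1$. If $(G,E)$ is a Heisenberg pair and $G$ acts freely and isometrically on $X$, then $\epsilon_E(X)=0$.
\end{theorem}

We recall some facts about closed $m$-manifolds $X$ with $\sec\geq-1$. The first two are due to Gromov \cite{Gr2}; see also \cite{Ch}. We write $d_x$ for the distance from $x$.

\begin{enumerate}
\item[(F1)] If $A\subset X$ is covered by $l$ unit balls, then the rank of $H_*(A)\to H_*(B(A,\varepsilon))$ over any field is at most $C(m,l,\varepsilon)$.
\item[(F2)] If $\diam X\leq1$ and $x_1,\dots,x_l\neq x$ are critical points of $d_x$ with $d_x(x_j)\geq2d_x(x_{j+1})$, then $l\leq C(m)$.
\end{enumerate}

Now let $X$, with base points, converge to an Alexandrov space $Y$. A function $f$ on an open subset of $Y$ is \emph{liftable} if it is a limit of uniformly Lipschitz, uniformly semiconcave functions on corresponding open subsets of $X$. Finite sums and minima of liftable functions are liftable. If $W$ is a ball or a relatively compact set $\{f>t\}$, we write $W^*$ for the corresponding set in $X$.

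\begin{enumerate}
\item[(F3)] For $y\in Y$ there is a fixed $r_y>0$ with the following property. If $x\to y$ and $0<r'<r\leq r_y$ are fixed, then $d_x$ has no critical value in $[r',r]$. So $B(x,r')\subset B(x,r)$ is a homotopy equivalence.
\item[(F4)] Let $f$ be liftable and concave, with $\{f\geq t\}$ compact and convex, and let $t<t'<\max f$. Then $\{f>t'\}^*\subset\{f>t\}^*$ has a homotopy inverse with bounded local Lipschitz constant.
\item[(F5)] Near every $y\in Y$ there is a liftable strictly concave function with its maximum at $y$. Its small superlevel sets are convex.
\end{enumerate}

Facts (F3) and (F4) follow from the lower semicontinuity of $|\nabla f|$ under convergence. The inverse in (F4) is the gradient flow at a fixed time; see \cite[Section 2]{KPT}. Fact (F5) is Perelman's construction \cite{Pe1}; see \cite[Section 4]{Ka} and \cite[Theorem 3.11]{Fu}.

We also use \emph{interleaving}: if $W_1\subset W_2\subset W_3\subset W_4$, and both $W_1\subset W_3$ and $W_2\subset W_4$ are homotopy equivalences, then so are all the inclusions.

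In the next two lemmas $(G,E)$ is a Heisenberg pair, and $G$ acts freely and isometrically on a closed connected $m$-manifold $X$ with $\sec\geq-o(1)$.

\begin{lemma}\label{lem:orbit}
Let $H\subset G$ have bounded index, and let $H\tilde x\subset X$ be an orbit of diameter one. Suppose that $U(r)=B(H\tilde x,r)$ is connected for all small fixed $r>0$. Then $\epsilon_E(U(r))=0$ for all sufficiently small fixed $r>0$.
\end{lemma}
\begin{proof}
Let $(Y,H_\infty,y)$ be the equivariant limit of $(X,H,\tilde x)$. The group $H_\infty$ is compact and nilpotent, and it is a Lie group by \cite{FY2}. So its identity component is a torus $T$. Almost homomorphisms to a compact Lie group are close to homomorphisms \cite{GKR}. Hence the convergence is realized by a homomorphism $\psi\colon H\to H_\infty$. Let $G'=\psi^{-1}(T)$, which has bounded index. The orbit $H_\infty y$ is connected of diameter one, so it equals $Ty=T/T_y=\R^k/\Z^k$ with $k\geq1$.

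Let $r$ be so small that (F3) applies to both $X$ and $X/H$, and that points of $Ty$ at distance less than $10r$ have flat distance less than $1/10$. Put $U=U(r)$. For $x\in U$ let $\vartheta(x)\in\R^k/\Z^k$ be the mean of the nearby points $\psi(g)y$, $g\in G'$, with weights $\max\{0,2r-d(x,g\tilde x)\}$. The map $\vartheta$ is $G'$-equivariant. Let $\hat U\to U$ be the pullback of $\R^k\to\R^k/\Z^k$. The group
\[\hat\Gamma=\{(g,v)\in G'\times\R^k:\psi(g)y=v\bmod\Z^k\}\]
acts isometrically on $\hat U$. Write $v(\gamma)$ for the second component of $\gamma$, choose $\hat x$ over $\tilde x$, and put $D(\gamma,\sigma)=B(\gamma\hat x,\sigma)$. For $\sigma\leq r$ this ball is mapped bijectively onto a ball of $X$. The set $v(\hat\Gamma)$ is $o(1)$-dense in $\R^k$. Moreover, each of $|v(\gamma)-v(\gamma')|$ and $d(\gamma\hat x,\gamma'\hat x)$ is below any given fixed positive bound once the other is below a suitable fixed positive bound.

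\emph{Step 1: for fixed $\sigma\in(0,r]$ and any coefficients, $H_*(D(1,\sigma))\to H_*(\hat U)$ is onto.} Put $\sigma_1=\sigma/(m+2)$, and take a much smaller fixed $\sigma_0$. By (F3), each class is carried by a map from a finite simplicial complex of dimension at most $m$ to the preimage of $U(\sigma_0)$. After subdivision, the closed star of each vertex $w$ is mapped into some $D(\gamma^0_w,2\sigma_0)$.

Contract the points $v(\gamma_w^0)$ linearly to $0$ in small steps, and approximate by points of $v(\hat\Gamma)$. If $\sigma_0$ is small enough, this gives elements $\gamma_w^j$, $0\leq j\leq l$, with $\gamma_w^l=1$ and
\[d(\gamma_w^j\hat x,\gamma_{w'}^{j'}\hat x)<\sigma_1\quad\text{if $w,w'$ lie in a common simplex and }|j-j'|\leq1.\]
For each $n$-simplex $\Sigma$ pick a vertex $w$, and set
\[D_j(\Sigma)=D(\gamma_w^j,(n+1)\sigma_1),\qquad D_j^+(\Sigma)=D(\gamma_w^j,(n+2)\sigma_1).\]
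These sets increase with $\Sigma$, and $D_j(\Sigma)\subset D^+_{j+1}(\Sigma)$. By (F3), $D_{j+1}(\Sigma)\subset D^+_{j+1}(\Sigma)$ is a homotopy equivalence. By induction over the skeleta, a map sending each $\Sigma$ into $D_j(\Sigma)$ can be deformed, within the sets $D^+_{j+1}(\Sigma)$, to one sending each $\Sigma$ into $D_{j+1}(\Sigma)$. After $l$ steps the image lies in $D(1,\sigma)$.

It follows that $H_*(\hat U;\Z)$ is finitely generated and, by (F1), that $\hat U$ has bounded Betti numbers over every field.

\emph{Step 2: the eigenvalues of $\Z^k\subset\hat\Gamma$ on $H_*(\hat U;\R)$ are roots of unity.} By (F4) and (F5), for a small fixed $\sigma$ there is a map $D(1,2\sigma)\to D(1,\sigma)$ with bounded local Lipschitz constant which is homotopic in $\hat U$ to the inclusion. Give a class in $H_*(\hat U;\R)$ the infimum of the masses of the Lipschitz cycles in $D(1,\sigma)$ representing it. This is finite by Step 1. It is a norm, as one sees by pairing with closed forms on $\hat U$. The elements $\gamma$ with $d(\gamma\hat x,\hat x)<\sigma$ act with uniformly bounded operator norm.

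If $v(\gamma)\to0$, this applies to $\gamma^j$ for some large $j$. So the eigenvalues of $\gamma$ have modulus at most $1+o(1)$. Its characteristic polynomial is integral of bounded degree, hence belongs to a fixed finite set. By Kronecker's theorem the eigenvalues are roots of unity. Choose $k$ such elements with linearly independent $v(\gamma)$. Their $|G|$-th powers generate a subgroup of finite index in $\Z^k$, which proves Step 2.

Let $\theta$ be the first coordinate of $\vartheta$. The associated cyclic covering is $\bar U=\hat U/\Z^{k-1}$. By Steps 1 and 2 and the spectral sequence of the covering $\hat U\to\bar U$, it satisfies the hypotheses of Lemma~\ref{lem:main}.
\end{proof}

Put $M=X/G$. For an open set $V\subset M$ with tame preimage $U\subset X$, write $\epsilon(V)=\epsilon_E(U)$. Call a pair $(x,\lambda)\in M\times(0,1]$ \emph{admissible} if
\begin{enumerate}
\item[(i)] $d_x$ has no critical value in $(\lambda,R\lambda]$ for any fixed $R$, and
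\item[(ii)] the fiber of $X\to M$ over $x$ is covered by boundedly many balls of radius $\lambda$.
\end{enumerate}

\begin{lemma}\label{lem:cover}
Let $(x,1)$ be admissible, and let $(M,x)\to(Y,y_0)$. If $\epsilon(B(x,2))\neq0$, then there are $y\in Y$ and a fixed $r\in(0,r_y]$ such that $\epsilon(B(x',r))\neq0$ whenever $x'\to y$.
\end{lemma}
\begin{proof}
The preimages of the balls in question are tame, by admissibility, (F1) and (F3). By interleaving, $\epsilon(B(x',r))$ for small $r$ depends only on $y$. We may assume that $Y$ is not a point.

If $Y$ is compact, then $M=B(x,2)$ by (i), and we set $f_0=1$. Otherwise let
\[f_0=3+\lim_{t\to\infty}\bigl(d(\cdot,Y\setminus B(y_0,t))-t\bigr).\]
This function is concave because $Y$ is non-negatively curved. It is liftable, by the same formula with $t$ growing slowly. It tends to $-\infty$ along every ray from $y_0$, so its superlevel sets are compact. Interleaving these sets with balls, using (i) and (F4), gives $\epsilon(\{f_0>0\}^*)=\epsilon(B(x,2))$.

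By (F5), cover $\{f_0\geq0\}$ by finitely many small convex sets $\{f_\alpha>0\}$, $\alpha=1,\dots,l$, with $f_\alpha$ liftable and strictly concave. For non-empty $S\subset\{1,\dots,l\}$ put $f_S=\min_{\alpha\in S\cup\{0\}}f_\alpha$. After subtracting a small constant from all the functions, no $f_S$ has maximum $0$. So either $\{f_S>0\}^*$ is empty, or $\max f_S>0$.

In the second case choose $\alpha\in S$ and fixed numbers $0<\kappa'\ll\kappa\ll\max f_S$. The function $f=f_S+\kappa'f_\alpha$ is strictly concave, and
\[\{f>3\kappa\}\Subset\{f_S>2\kappa\}\Subset\{f>\kappa\}\Subset\{f_S>0\}.\]
The superlevel sets of $f$ shrink to its unique maximum point $y_S$, so they interleave with the small balls around $y_S$. By (F3) and (F4), $\epsilon(\{f_S>0\}^*)=\epsilon(B(y_S,r)^*)$ for small $r$. The Mayer--Vietoris sequence now gives
\[\epsilon(B(x,2))=\sum_{\max f_S>0}(-1)^{|S|-1}\epsilon(B(y_S,r)^*),\]
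and one of the terms is non-zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanish}]
Suppose that $\epsilon_E(X)\neq0$. We construct admissible pairs $(x_j,\lambda_j)$ with $\epsilon(B(x_j,2\lambda_j))\neq0$, for all fixed $j\geq0$. Start with $\lambda_0=1$ and any $x_0$.

Given $(x_j,\lambda_j)$, rescale so that $\lambda_j=1$, and take $y$ and $r$ from Lemma~\ref{lem:cover}. Let $\delta(x)$ be the largest critical value of $d_x$ in $(0,r]$, or $0$ if there is none. By (F3), $\delta(x)\to0$ whenever $x\to y$. We claim that $x\to y$ can be chosen with
\begin{equation}\label{eq:pick}
\delta(x')\geq\delta(x)/2\quad\text{whenever }d(x,x')\leq R\,\delta(x),
\end{equation}
for some large $R$. Start with any $x\to y$ and a large $R$ with $R\,\delta(x)\to0$. As long as \eqref{eq:pick} fails, replace $x$ by an offending $x'$. This stops, since positive values of $\delta$ are at least the injectivity radius. The total displacement is at most twice the initial value of $R\,\delta(x)$. This proves the claim.

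The preimage of $B(x,r)$ has boundedly many components. Their stabilizers have bounded index and so contain $E$. Choose a component $U$ with $\epsilon_E(U)\neq0$. Let $H$ be its stabilizer, and let $\tilde x\in U$ lie over $x$. For $\delta(x)<\sigma\leq r$ the inclusion $B(H\tilde x,\sigma)\subset U$ is a homotopy equivalence. The number $\rho=\diam H\tilde x$ is positive. It is bounded, by (ii) and the connectedness of $U$.

If $\delta(x)/\rho\to0$, then Lemma~\ref{lem:orbit}, applied after rescaling by $1/\rho$, gives $\epsilon_E(U)=0$. Hence $\delta(x)>0$ and $\rho/\delta(x)$ is bounded. By volume comparison, $(x_{j+1},\lambda_{j+1})=(x,\delta(x))$ is admissible, and $\epsilon(B(x,2\delta(x)))=\epsilon(B(x,r))\neq0$.

Return to the original metric, in which $\lambda_{j+1}=o(\lambda_j)$. For fixed $l>j$, the ratio $d(x_l,x_{j+1})/\lambda_{j+1}$ is bounded. So \eqref{eq:pick} and (F3) show that $d_{x_l}$ has a critical value which is at least $\lambda_{j+1}/2$ and is $o(\lambda_j)$. This holds for $j=0,\dots,l-1$, and $l$ is arbitrary, contradicting (F2).
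\end{proof}

To deduce Theorem~\ref{thm:six} we need the following known results.

\begin{theorem}[\cite{Gr1,KPT}]\label{thm:known}
Let $M^m$ be almost non-negatively curved. Then $\pi_1(M)$ is generated by $C(m)$ elements and has a nilpotent subgroup of index at most $C(m)$. The universal covering $\tilde M$ is homotopy equivalent to a simply connected closed manifold whose total Betti number over any field is at most $C(m)$. A finite covering of $M$ is a nilpotent space. In particular, the eigenvalues of deck transformations on $H_*(\tilde M;\Q)$ are roots of unity.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:six}]
It suffices to find a subgroup of bounded index for every sequence of such manifolds $M$. We may assume that $\Gamma=\pi_1(M)$ is nilpotent. Its torsion subgroup $\Theta$ is finite and is the product of its Sylow subgroups. Let $n$ be the dimension of the closed manifold in Theorem~\ref{thm:known}; note that $n\neq1$.

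The abelian subgroups of $\Theta$ have bounded rank. Indeed, if $P=(\Z/p)^r$ acts freely on $\tilde M$, then $H^{m+1}(P;\F_p)$ is killed in the spectral sequence of the covering. So $\binom{m+r}{m+1}\leq C(m)\binom{m+r-1}{m}$, which bounds $r$.

We will treat one prime at a time, using the following remark. Suppose that to each prime $p$ we attach a power of $p$, and that this power is bounded for every sequence of primes. Choosing the worst prime gives a common bound $j$, so the product over all primes is at most $j!$.

\emph{Case $n=6$.} Then $\Gamma$ is finite and $\tilde M$ is closed. We can choose the metric on $M$ so that $\tilde M$ has $\sec\geq-o(1)$ and $\diam\leq1$. For a Heisenberg pair in $\Gamma$, Lemma~\ref{lem:duality} would give $\epsilon_E(\tilde M)>0$, contrary to Theorem~\ref{thm:vanish}. By Lemma~\ref{lem:pair}, every Sylow subgroup has an abelian subgroup of bounded index. By Lemma~\ref{lem:duality} it has no big subgroup of rank three. So $\Gamma$ has an abelian subgroup of bounded index with two generators.

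\emph{Case $n\in\{3,5\}$.} By Lemma~\ref{lem:duality}, $\Theta$ has no big subgroup of rank two. By Lemma~\ref{lem:pair} it therefore has a cyclic subgroup of bounded index $j$. The $j!$-th powers generate a characteristic cyclic subgroup $A\subset\Theta$ of bounded index.

Since $\Gamma$ is nilpotent, each $\gamma\in\Gamma$ acts on the Sylow subgroup $A_p$ with $p$-power order. If this order were large, Lemmas~\ref{lem:trace} and~\ref{lem:char} would give $\epsilon_{A_p}(\tilde M)=0$, contrary to Lemma~\ref{lem:duality}. So the image of $\Gamma$ in $\Aut(A)$ has bounded exponent. It is abelian with boundedly many generators, hence of bounded order. We may thus assume that $A$ is central in $\Gamma$. Then the image of $\Gamma$ in $\Aut(\Theta)$ has order at most $|\Aut(\Theta/A)|\cdot|\Hom(\Theta/A,A)|$, which is bounded. The centralizer of $\Theta$ is the required subgroup. If $\Gamma$ is finite we take $A$ instead.

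\emph{Case $n\in\{0,2,4\}$.} Here $0<\chi(\tilde M)\leq C(m)$. The order of each Sylow subgroup of $\Theta$ divides $\chi(\tilde M)$, as its minimal model shows. So $|\Theta|$ is bounded, and we conclude as before with $A=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:FY}]
By the soul theorem we may assume that $M$ is closed of dimension at most six. Then $\tilde M=X\times\R^h$ isometrically, with $X$ closed \cite{CG}. By Bieberbach's theorems we may assume that the group $\Gamma$ of Theorem~\ref{thm:six} acts on $\R^h$ by translations. The kernel of this action is the central torsion subgroup $\Theta$.

If $h\leq1$, then $\Gamma/\Theta$ is cyclic and $\Gamma$ is abelian. If $h=2$ and $\dim X=4$, then $|\Theta|\leq\chi(X)$ is bounded. For lifts $a,b$ of a basis of $\Gamma/\Theta$, the group $\langle\Theta,a,b^{|\Theta|}\rangle$ is abelian of index $|\Theta|$.

In the remaining cases $\dim X\leq3$; compare \cite{BNS1}. By uniformization and Hamilton's Ricci flow \cite{Ha}, the isometry group of $X$ embeds in $O(4)$. A nilpotent subgroup of $U(4)$ is monomial, so it has an abelian subgroup of index at most $24$. Hence $\Gamma\subset O(4)\times\R^h$ is $24$-abelian. This last argument uses only that $\Gamma$ is nilpotent, so it is valid for all $h$.
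\end{proof}

\section{Torus actions}\label{sec:torus}

Let a torus $H$ act continuously on an almost non-negatively curved $M^m$, and let $N$ be a component of $M^H$. The action lifts to $\tilde M$, and the total rational Betti number of $\tilde M^H$ is at most that of $\tilde M$ \cite{Bo}. As in Wiemeler's \cite[Lemma 2.1]{Wi}, Theorem~\ref{thm:known} then gives:
\begin{enumerate}
\item[(W)] The image $\Gamma_N$ of $\pi_1(N)\to\pi_1(M)$ has index at most $C(m)$. A component $\tilde N$ of the preimage of $N$ in $\tilde M$ has $b_1(\tilde N)\leq C(m)$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Pass to a minimal stratum $N/T$ inside the given one. Its dimension is at most $d$, and we denote it again by $d$. The quotient $T'$ of $T$ which acts effectively on $N$ has finite isotropy groups.

We first show that the action on $N$ is automatically locally smooth. Fixed point components of torus actions on manifolds are integral cohomology manifolds, and they are orientable if the ambient manifold is \cite[Chapter V]{Bo}. Let $S$ be a slice at $x\in N$. Then $T'\times S$ is a finite covering of an open subset of $N$. Factors of cohomology manifolds are cohomology manifolds, and separable metrizable cohomology manifolds of dimension at most two are topological manifolds \cite[V.15, V.16]{Br}. Since $\dim S=\dim S/T'_x\leq2$, the slice is a manifold. Finite group actions in these dimensions are locally linear, which proves the assertion.

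So $N/T'$ is a closed $d$-dimensional orbifold. Its orbifold fundamental group is the quotient of $\pi_1(N)$ by the image of $\pi_1(T')$, which is central. Let $\bar\Gamma$ be the corresponding central quotient of $\Gamma_N$. If $d\leq1$, then $\bar\Gamma$ has a cyclic subgroup of index at most two. Its preimage in $\Gamma_N$ is abelian, and (W) gives (a).

Let $d=2$, and let $\Sigma$ be the space underlying the orbifold covering of $N/T'$ with group $\bar\Gamma$. It is the orbit space of the orientable manifold $\tilde N$ under the universal covering group of $T'$. So $\Sigma$ is an orientable surface without boundary, and $b_1(\Sigma)\leq b_1(\tilde N)\leq C(m)$. The group $\bar\Gamma$ acts on it effectively, properly and cocompactly, and hence preserves a complete metric of constant curvature.

In the spherical case $\bar\Gamma$ is a finite subgroup of $O(3)$. In the flat case it is a quotient of a plane crystallographic group. In the hyperbolic case $\pi_1(\Sigma)$ is a finitely generated normal subgroup of a cocompact discrete group of isometries of the hyperbolic plane, so it is trivial or of finite index. It is not trivial, because $\bar\Gamma$ is virtually nilpotent. So $\Sigma$ is closed, and $|\bar\Gamma|\leq84\,b_1(\Sigma)$ by Hurwitz's theorem.

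In each case $\bar\Gamma$ has an abelian subgroup with two generators and index at most $C(m)$. The commutator subgroup of its preimage in $\Gamma_N$ is cyclic and central, and (W) gives (b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:isom}]
The relevant fixed point component $N$ is totally geodesic, so it has $\sec\geq0$. By (W) it suffices to treat $\pi_1(N)$. If $\dim N\leq6$, use Corollary~\ref{cor:FY}.

In the other case $N$ is a principal torus bundle over a closed manifold $S$ with $\sec\geq0$ and $\dim S\leq5$. Write $\tilde S=X\times\R^h$ with $X$ closed. If $\dim X=5$, then $\pi_1(S)$ has a cyclic subgroup of bounded index by Theorem~\ref{thm:six}. The same holds if $\dim X=4$, since then $h\leq1$ and finite subgroups have order at most $\chi(X)$. The preimage of this cyclic group in $\pi_1(N)$ is abelian. If $\dim X\leq3$, the universal covering of $N$ is homotopy equivalent to a point, $S^2$ or $S^3$. Then the last paragraph of the proof of Corollary~\ref{cor:FY} applies to $N$.
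\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Sharpness}
Let $L_p=S^3/(\Z/p)$, where $\Z/p$ lies in the Hopf circle. The manifolds $L_p\times L_p$ show that two generators are needed in Theorem~\ref{thm:six}.

Let $N\to T^2$ be the circle bundle of Euler number one. It is almost flat, its circle action has a two-dimensional orbit space, and $\pi_1(N)$ is not virtually abelian. So Theorem~\ref{thm:torus}(a) fails for $d=2$.

It fails even for virtually abelian groups. The five-manifold $M_p=N\times_{S^1}L_p$, formed with the free Hopf action on $L_p$, is almost non-negatively curved by O'Neill's formula. Its fundamental group is
\[\langle a,b,c\mid[a,b]=c,\ [a,c]=[b,c]=c^p=1\rangle,\]
in which the least index of an abelian subgroup is $p$. The linear two-torus action on $L_p$ induces an action on $M_p$ with a stratum homeomorphic to $T^2$. So neither Theorem~\ref{thm:six} nor Theorem~\ref{thm:torus}(b) can be improved to give an abelian subgroup of bounded index.

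\subsection{Dimension seven}
Theorem~\ref{thm:vanish} holds in every dimension. For a simply connected closed seven-manifold $X$ and $E$ of rank two, however, the symmetry $b_j=b_{5-j}$ from the proof of Lemma~\ref{lem:duality} already forces $\epsilon_E(X)=0$. So our invariant gives no obstruction there.

\end{document}
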